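\documentclass[11pt]{elsarticle}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Jac}{Jac}
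\DeclareMathOperator{\vol}{vol}
\makeatletter
\def\ps@pprintTitle{\let\@oddhead\@empty\let\@evenhead\@empty\def\@oddfoot{}\let\@evenfoot\@oddfoot}
\makeatother

\begin{document}
\begin{frontmatter}
\title{The Pierce--Birkhoff conjecture for smooth splines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A spline on $\RR^n$ is a continuous function which is polynomial on each piece of a finite semialgebraic partition. The Pierce--Birkhoff conjecture asserts that every such function is a maximum of minima of finitely many polynomials. It holds for $n\leqslant 2$, and it has recently been disproved in higher dimension. In this article we prove the conjecture, in every dimension and for every partition, for splines of class $C^r$, where $r$ depends only on $n$. The polynomials in the representation have degree linear in the degree of the spline. The proof rests on a connectedness theorem, which shows that the connectedness conjecture of Lucas, Madden, Schaub and Spivakovsky holds up to a uniform power. As a second application, we show that the connected components of a set defined by strict polynomial inequalities of degree $d$ can be described by polynomials of degree $O_n(d)$.
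\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}
Piecewise polynomial functions are basic objects in approximation theory, geometric modeling and real algebraic geometry. In this article, a \emph{spline} of degree at most $d$ is a continuous function $f\colon\RR^n\to\RR$ which agrees with a polynomial of degree at most $d$ on each piece of a finite semialgebraic partition of $\RR^n$. The walls between the pieces may be curved and singular, as for the semialgebraic splines of \cite{DSS}. One can also produce splines without specifying a partition, by taking
\begin{equation}\label{eq:maxmin}
f=\max_{i}\,\min_{j}\,h_{ij}
\end{equation}
for finitely many polynomials $h_{ij}$. The \emph{Pierce--Birkhoff conjecture} states that every spline is of this form. It originates in the work of Birkhoff and Pierce \cite{BP} and of Henriksen and Isbell \cite{HI} on lattice-ordered rings.

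Mah\'e proved the conjecture for $n\leqslant2$ \cite{Mahe84}. His theorem was extended to arbitrary ordered fields \cite{Delzell}, to smooth affine surfaces \cite{Wagner}, and to regular rings of dimension two \cite{LMSS12}. Madden reformulated the problem in terms of pairs of points of the real spectrum and their separating ideal \cite{Madden}. Building on this, Lucas, Madden, Schaub and Spivakovsky introduced the \emph{connectedness conjecture}, showed that it implies the Pierce--Birkhoff conjecture, and proved it when one of the two points is monomial \cite{LMSS09}. Partial results in three variables can be found in \cite{LSS,Mahe07}. In arbitrary dimension, Lai and Lim proved the conjecture for partitions by hyperplanes \cite{LL}. For general partitions it is false: Lai, Lim and Ren recently gave a piecewise quadratic counterexample for $n=30$, and reported others in dimensions down to $n=5$ \cite{LLR}.

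The function constructed in \cite{LLR} is not differentiable, whereas the splines of approximation theory are usually required to be of class $C^r$. Our main result is that a fixed amount of smoothness restores the conjecture in every dimension, with no condition on the partition or on the degree.

\begin{theorem}\label{thm:PB}
For every $n\geqslant1$ there is an integer $\kappa=\kappa(n)$ with the following property. Every spline $f\colon\RR^n\to\RR$ of class $C^{\kappa-1}$ is of the form \eqref{eq:maxmin}. If $f$ has degree at most $d$, with $d\geqslant 1$, then the $h_{ij}$ can be chosen of degree at most $4\kappa d$.
\end{theorem}

Smoothness enters only through the classical fact that the jump of a $C^r$-spline across a wall is divisible by the $(r+1)$-st power of the equation of the wall. The substance of the proof is the statement that two points of the real spectrum which are not separated by polynomials of a certain size can be joined without crossing any wall of much larger size. It gives the connectedness conjecture up to the power $\kappa$ (Corollary \ref{cor:connectedness}), and it has a consequence which does not involve splines.

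\begin{theorem}\label{thm:components}
Let $g_1,\dots,g_s\in\RR[x_1,\dots,x_n]$ have degree at most $d$, with $d\geqslant 1$. Every connected component of $\{g_1\cdots g_s\neq0\}$ is a finite Boolean combination of sets $\{h>0\}$ with $\deg h\leqslant2\kappa(n)\,d$.
\end{theorem}

For $n=1$ a statement of this kind follows from Thom's lemma. In general, the known descriptions of connected components come from roadmap algorithms \cite{BPR,HRS}, and the bound on the degrees in \cite[Theorem 10.2]{BPR} is $d^{O(n^3)}$. Those results also allow equations and bound the number of polynomials, which Theorem \ref{thm:components} does not.

Our method is to count the values that a valuation takes on polynomials of bounded degree and size. When both bounds are scaled by $k$, the number of values grows at most by the factor $k^n$. We use this inequality in two ways. First, at the points that we call \emph{stable}, products of a fixed set of polynomials account for nearly all the values. This leaves no room for a second connected component. Second, the inequality bounds orders of vanishing along certain curves in terms of $n$ alone. This lets us move two points along such curves while keeping them unseparated. After at most $n$ moves we arrive at a stable point.

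The sections are arranged as follows. In Section \ref{sec:levels} we set up the notation, state the connectedness theorem (Theorem \ref{thm:main}), and prove the counting inequality. Section \ref{sec:stable} treats stable points, and Section \ref{sec:moving} describes the moves. In Section \ref{sec:proof} we combine the two and prove Theorem \ref{thm:main}. Theorems \ref{thm:PB} and \ref{thm:components} are deduced in Section \ref{sec:applications}, and Section \ref{sec:conclusions} contains some closing remarks. The facts from complex analysis that we need are collected in \ref{app:branches}.

\section{Signs and values of polynomials at a point}\label{sec:levels}
In this section we replace points of the real spectrum by points with power series coordinates, and we measure how well two such points agree. We write $\mcA=\RR[x_1,\dots,x_n]$, and $\mcA_d$ for the polynomials of degree at most $d$. We refer to \cite{BCR} for the real spectrum $\Sper\mcA$, Thom's lemma, Hardt's triviality theorem and the Tarski--Seidenberg transfer principle. If $S\subseteq\RR^n$ is semialgebraic, then $\widetilde S\subseteq\Sper\mcA$ is the associated constructible set, and $S(\KK)$ is the extension of $S$ to a real closed field $\KK\supseteq\RR$.

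\subsection{Points with Hahn series coordinates}
For a divisible subgroup $\Gamma\subseteq\RR$, let $\FF_\Gamma$ be the field of series $\sum_{\gamma\in\Gamma}c_\gamma t^\gamma$ with real coefficients and well-ordered support. It is real closed, and the sign of a series is that of its first coefficient. We put $\FF=\FF_\RR$. Well-ordered subsets of $\RR$ are countable, so finitely many elements of $\FF$ always lie in some $\FF_\Gamma$ with $\Gamma$ countable.

Let $\nu$ be the order in $t$ on $\FF$ and on its algebraic closure $\FF[\ii]$, with $\nu(0)=\infty$. An element $\psi$ is \emph{bounded} if $\nu(\psi)\geqslant0$, in which case $\st(\psi)$ denotes its constant term. It is \emph{infinitesimal} if $\nu(\psi)>0$. We write $\psi\approx\psi'$ if $\nu(\psi-\psi')>\nu(\psi)$. The \emph{value} of $h$ at a point $p$ is $\nu_p(h)=\nu(h(p))$.

If two polynomials have the same finite value at $a\in\FF^n$, then a nontrivial real combination of them has a larger value. Hence, in a finite dimensional space of polynomials, we obtain a basis by choosing one element for each value which does not exceed a given bound, together with a basis of the subspace of elements whose value exceeds the bound.

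\begin{lemma}\label{lem:realize}
Let $S\subseteq\RR^n$ be semialgebraic, $\alpha\in\widetilde S$, and $d\geqslant0$. There is $a\in S(\FF)$ such that every $h\in\mcA_d$ has the same sign at $a$ and at $\alpha$.
\end{lemma}
\begin{proof}
Represent $\alpha$ by a point over a real closed extension of $\RR$. The convex hull of $\RR$ in this field is a valuation ring with residue field $\RR$. So $\mcA_d$ has a basis $e_1,\dots,e_m,h_1,\dots,h_l$ such that the conditions
\[
h_j=0,\qquad e_i>0,\qquad e_{i+1}<\varepsilon e_i
\]
hold at $\alpha$ for every real $\varepsilon>0$. By transfer, they hold at some point of $S$ for each real $\varepsilon>0$, and therefore at some $a\in S(\FF)$ for $\varepsilon=t$. At both $a$ and $\alpha$, the sign of $\sum c_ie_i+\sum c'_jh_j$ is that of the first nonzero $c_i$, or zero if there is none.
\end{proof}

\subsection{Agreement up to a given level}
\begin{definition}\label{def:gauge}
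Let $a\in\FF^n$ have bounded coordinates. A \emph{gauge} for $a$ is a pair $(g,D)$, where $D\geqslant1$ is an integer, $g\in\mcA_D$, and $g(a)$ is positive and infinitesimal. For an integer $k\geqslant1$ we put
\[
W_k(a)=\{h\in\mcA_{kD}\colon\nu_a(h)\leqslant k\nu_a(g)\},\qquad
N_k(a)=\{h\in\mcA_{kD}\colon\nu_a(h)>k\nu_a(g)\}.
\]
For $b\in\FF^n$, we write $a\sim_kb$ if every $h\in W_k(a)$ has the same sign at $a$ and at $b$. We say that $a$ is \emph{joined} to $b$ if there is a continuous semialgebraic path in $\FF^n$ from $a$ to $b$ on which no element of $W_1(a)$ vanishes.
\end{definition}

The sets $W_k(a)$ increase with $k$ and satisfy $W_j(a)W_k(a)\subseteq W_{j+k}(a)$. Replacing $(g,D)$ by the gauge $(g^k,kD)$ replaces $W_j(a)$ by $W_{jk}(a)$.

\begin{lemma}\label{lem:agree}
Suppose $a\sim_kb$. If $h\in W_k(a)$ and $h'\in\mcA_{kD}$, then
\begin{equation}\label{eq:agree}
\nu_a(h')>\nu_a(h)\iff\nu_b(h')>\nu_b(h).
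\end{equation}
Moreover, $b$ is bounded, $(g,D)$ is a gauge for $b$, and $W_j(b)=W_j(a)$ for $j\leqslant k$.
\end{lemma}
\begin{proof}
We may assume $h(a)>0$ and $h'(a)\geqslant0$. If $\nu_a(h')>\nu_a(h)$, then for every real $\varepsilon>0$ the polynomials $\varepsilon h\pm h'$ lie in $W_k(a)$ and are positive at $a$, hence at $b$. If $\nu_a(h')\leqslant\nu_a(h)$, the same holds for $h'-\varepsilon h$ with $\varepsilon$ small. This proves \eqref{eq:agree}. For a large real $c$ we have $c\pm x_i\in W_1(a)$, so $b$ is bounded. The remaining claims follow from \eqref{eq:agree} with $h=1$ and $h=g^j$.
\end{proof}

Applying \eqref{eq:agree} to $h'-h$, we see that $h'(a)\approx h(a)$ if and only if $h'(b)\approx h(b)$. We can now state the result from which the others will follow.

\begin{theorem}\label{thm:main}
For every $n\geqslant1$ there is an integer $\kappa=\kappa(n)$ with the following property. If $a\in\FF^n$ is bounded, $(g,D)$ is a gauge for $a$, and $a\sim_\kappa b$, then $a$ is joined to $b$.
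\end{theorem}

\subsection{A bound on the number of values}
The next lemma is a finite version of the count behind Lech's inequality for multiplicities \cite{Lech}. It is the reason why our constants do not depend on $a$, $g$ or $D$.

\begin{lemma}\label{lem:growth}
Let $L\geqslant1$, let $\lambda$ be the number of values of $\nu_a$ on $W_L(a)$, and let $I\subseteq\mcA$ be the ideal generated by $N_L(a)$. For $k\geqslant1$, a family in $\mcA_{kLD}$ which is linearly independent modulo $I^k$ has at most $k^n\lambda$ members.
\end{lemma}
\begin{proof}
Fix a monomial order which refines the degree. For any ideal $I'$, the dimension of $\mcA_d/(I'\cap\mcA_d)$ is the number of monomials of degree at most $d$ outside the initial ideal $\mathrm{in}(I')$. For $I'=I$ and $d=LD$ this number is at most $\lambda$. Let $x^{\mathbf j}\notin\mathrm{in}(I^k)$ have degree at most $kLD$, and round $\mathbf j/k$ down in each coordinate. The monomial $x^{\lfloor\mathbf j/k\rfloor}$ has degree at most $LD$. It is not in $\mathrm{in}(I)$, because its $k$-th power divides $x^{\mathbf j}$. The map $\mathbf j\mapsto\lfloor\mathbf j/k\rfloor$ has fibers of size at most $k^n$, and the lemma follows.
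\end{proof}

\section{Connectedness at stable points}\label{sec:stable}
In this section we prove Theorem \ref{thm:main} for points at which polynomials behave, up to a high level, like monomials in $n$ suitable functions. The monomial points of \cite{LMSS09} are the model case. Throughout, $a$ is bounded and $(g,D)$ is a gauge for $a$. For $\theta\in\FF^n$, we denote by $\theta h$ the derivative of $h$ at $a$ in the direction $\theta$. We write $\Jac$ for the Jacobian determinant.

\begin{definition}[Stable points]\label{def:stable}
Let $L\leqslant K$ be positive integers. The point $a$ is \emph{$(L,K)$-stable} if there are $u_1,\dots,u_n\in W_L(a)$ with $\Jac(u_1,\dots,u_n)\in W_L(a)$, and vectors $\theta_1,\dots,\theta_n\in\FF^n$, such that
\begin{enumerate}[(S1)]
\item $\nu(\theta_ih)\geqslant\nu_a(h)$ for all $i$ and all $h\in W_K(a)$;
\item the real matrix with entries $\st\bigl(\theta_iu_j/u_j(a)\bigr)$ is invertible.
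\end{enumerate}
\end{definition}

\begin{example}\label{ex:stable}
Take $n=2$ and the gauge $(x_1,1)$. At $a=(t,t^{\sqrt2})$, distinct monomials have distinct values. Thus $a$ is $(2,K)$-stable for every $K\geqslant 2$, with $u_j=x_j$, $\theta_1=(t,0)$ and $\theta_2=(0,t^{\sqrt2})$. On the other hand, $a=(t,0)$ is not $(L,K)$-stable for any $K>L$. Condition (S1) for $x_1^K$ and $x_1^K+x_2$ forces the second coordinate of each $\theta_i$ to have order at least $K$, and then the matrix in (S2) has rank at most one.\hfill$\diamond$
\end{example}

We fix the following integers, which depend only on $n$:
\begin{equation}\label{eq:constants}
k_0=6^nn!,\qquad k_1=6^{n+1}(n+1)!+1,\qquad k_2=k_0k_1+3,\qquad k_3=2n^2(k_2+1).
\end{equation}

\begin{proposition}\label{prop:stable}
Let $K=k_3L$. If $a$ is $(L,K)$-stable and $a\sim_Kb$, then $a$ is joined to $b$.
\end{proposition}

The proof occupies the rest of the section, in which we keep these hypotheses. We put
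\[
P=2n^2L,\qquad T=\nu_a\bigl(W_P(a)\bigr),\qquad\lambda=|T|,
\]
so that $K=(k_2+1)P$, and we let $I$ be the ideal generated by $N_P(a)$.

\subsection{The additive structure of the values}
For $h\in W_{k_2P}(a)$, let $\gamma(h)\in\RR^n$ have coordinates $\st(\theta_ih/h(a))$. By the Leibniz rule, $\gamma$ takes products to sums. Applying (S1) to $g^K$ and to $g^K+h$ for $h\in N_K(a)$, we get
\[
\nu(\theta_ih)\geqslant\min\{\nu_a(h),K\nu_a(g)\}\qquad\text{for all }h\in\mcA_{KD}.
\]
If $h,h'\in W_{k_2P}(a)$ have the same value, then $h'-ch$ has a larger value for some real $c\ne0$, and this inequality gives $\gamma(h')=\gamma(h)$. So $\gamma(h)$ depends only on $\nu_a(h)$. By (S2), the numbers $0,\nu_a(u_1),\dots,\nu_a(u_n)$ are therefore distinct. They are smaller than $P\nu_a(g)$.

After changing signs we may assume $u_j(a)>0$. For each $\tau\in T$ we choose $e_\tau\in W_P(a)$ with $\nu_a(e_\tau)=\tau$ and $e_\tau(a)>0$, in such a way that $1,u_1,\dots,u_n$ and $g^P$ are among the $e_\tau$. A \emph{$k$-product} is an expression $m=e_{\tau_1}\cdots e_{\tau_k}$, where factors may repeat or be equal to $1$. The values of the $k$-products at $a$ form the $k$-fold sumset $kT$. Products with distinct values are linearly independent modulo $I^k$, so Lemma \ref{lem:growth} gives
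\begin{equation}\label{eq:sumset}
|kT|\leqslant k^n\lambda.
\end{equation}
A \emph{relation} is a quotient $m/m'$ of two $k_1$-products with $\nu_a(m)=\nu_a(m')$. A map $\chi\colon T\to\RR^l$ with $\chi(0)=0$ is \emph{additive of order $k$} if $\chi(\tau_1)+\dots+\chi(\tau_k)$ depends only on $\tau_1+\dots+\tau_k$. These maps are the Freiman homomorphisms of additive combinatorics \cite{TaoVu}. For instance, $\tau\mapsto\gamma(e_\tau)$ is additive of order $k_2$, and its image spans $\RR^n$.

\begin{lemma}\label{lem:freiman}\leavevmode
\begin{enumerate}[(a)]
\item If $\chi\colon T\to\RR^l$ is additive of order $j+1$ and its image spans $\RR^l$, then
\[
|(j+1)T|\geqslant\frac{j^l\lambda}{3^l\,l!}.
\]
\item There is an injective map $\xi\colon T\to\QQ^n$, additive of order $k_1$, which sends the $\nu_a(u_j)$ to the standard basis vectors and has the following property. For each $\tau\in T$, some positive integer power of $e_\tau/u^{\xi(\tau)}$ is a product of relations.
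\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose $\tau_1,\dots,\tau_l\in T$ which maximize $|\det(\chi(\tau_1),\dots,\chi(\tau_l))|$. In the basis formed by the $\chi(\tau_i)$, Cramer's rule gives $\chi(T)\subseteq[-1,1]^l$. Hence there is $T'\subseteq T$ with $|T'|\geqslant\lambda/3^l$ whose image lies in a cube of side $2/3$. Consider the sums $\tau+\sum j_i\tau_i$, with $\tau\in T'$ and integers $j_i\geqslant0$ such that $\sum j_i\leqslant j$. If two of them coincide, applying $\chi$ shows that their vectors $(j_i)$ differ by at most $2/3$ in each coordinate. Then these vectors are equal, and so are the elements $\tau$. We have thus found $\binom{j+l}{l}|T'|$ distinct elements of $(j+1)T$.

(b) Let $V$ be the quotient of $\QQ^T$ by the span of the basis vector indexed by $0$ and the exponent vectors of the relations. The linear maps $V\to\RR^l$ correspond to the maps $T\to\RR^l$ which are additive of order $k_1$. If $\dim V>n$, then (a) with $l=n+1$ and $j=k_1-1$ gives $|(j+1)T|\geqslant2^{n+1}j^n\lambda$, contradicting \eqref{eq:sumset}. So $\dim V\leqslant n$. By (S2) and the additivity of $\gamma$, the classes of $\nu_a(u_1),\dots,\nu_a(u_n)$ are independent in $V$, hence they form a basis. Let $\xi(\tau)$ be the coordinate vector of the class of $\tau$. Clearing denominators gives the stated property. It implies $\tau=\sum_j\xi_j(\tau)\nu_a(u_j)$, so $\xi$ is injective.
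\end{proof}

For a product $m=e_{\tau_1}\cdots e_{\tau_k}$ we write $\xi(m)=\sum\xi(\tau_i)$.

\subsection{Admissible points}
We call \emph{test functions} the following finitely many rational functions: $q/\st(q(a))$ for each relation $q$, and $1+h/g^P$ for each $h$ in a fixed basis of $N_P(a)$. Each of them has the form $m_1/m_2$, where $m_1\in\mcA_{k_1PD}$ and $m_2$ is a $k_1$-product. Let $\mcP\subseteq\QQ^n$ be the set of vectors $\xi(m)-\xi(m')$, where $m,m'$ are $k_2$-products with $\nu_a(m)>\nu_a(m')$. We write $u=(u_1,\dots,u_n)$ and $\nu_p(u)=(\nu_p(u_1),\dots,\nu_p(u_n))$.

\begin{definition}
A point $p\in\FF^n$ is \emph{admissible} if $e_\tau(p)>0$ for all $\tau\in T$, $|\delta(p)-1|\leqslant1/2$ for all test functions $\delta$, and $\langle\xi,\nu_p(u)\rangle>0$ for all $\xi\in\mcP$. It is \emph{strictly admissible} if in addition $\delta(p)\approx1$ for all $\delta$.
\end{definition}

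Let $p$ be admissible. The relations have value $0$ at $p$, so Lemma \ref{lem:freiman}(b) gives
\begin{equation}\label{eq:linear}
\nu_p(m)=\langle\xi(m),\nu_p(u)\rangle\qquad\text{for every product }m.
\end{equation}
Thus $k_2$-products with distinct values at $a$ have distinct values at $p$, in the same order. In particular $\nu_p(g)>0$ and $0\leqslant\nu_p(e_\tau)\leqslant P\nu_p(g)$. The elements of $N_P(a)$ have value at least $P\nu_p(g)$ at $p$. Together with the $e_\tau$ they span $\mcA_{PD}$, so $p$ is bounded, and consequently
\begin{equation}\label{eq:ideal}
\nu_p(h)\geqslant kP\nu_p(g)\qquad\text{for all }h\in I^k.
\end{equation}
If $p$ is strictly admissible, the elements of $N_P(a)$ have value greater than $P\nu_p(g)$. In that case each $h\in W_P(a)$ satisfies $h(p)\approx ce_\tau(p)$, with $\tau=\nu_a(h)$ and a real $c\neq0$, so
\begin{equation}\label{eq:nonzero}
h(p)\neq0\qquad\text{for all }h\in W_P(a).
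\end{equation}
By Lemmas \ref{lem:agree} and \ref{lem:freiman}(b), both $a$ and $b$ are strictly admissible.

\begin{lemma}\label{lem:gap}
There is a real $\eta\in(0,1/2)$ such that every admissible point $p$ with $|\delta(p)-1|\leqslant\eta$ for all test functions $\delta$ is strictly admissible.
\end{lemma}
\begin{proof}
It suffices to show that, for each test function $\delta=m_1/m_2$, there are at most $k_0$ numbers of the form $\st(\delta(p))$ with $p$ admissible. Suppose that admissible points $p_0,\dots,p_{k_0}$ give distinct such numbers. Let $m$ run through a set of $k_2$-products with one member for each value in $k_2T$. Put $j=k_2-1$, so that $k_2+k_0k_1+1=2j$. We claim that the polynomials
\[
m\,m_1^im_2^{k_0-i}\in\mcA_{2jPD},\qquad0\leqslant i\leqslant k_0,
\]
are linearly independent modulo $I^{2j}$.

A nontrivial combination of them has the form $m_2^{k_0}\sum_mm\,\Phi_m(\delta)$, where the $\Phi_m$ are real univariate polynomials of degree at most $k_0$, not all zero. Take $m$ of least value with $\Phi_m\neq0$, and a point $p=p_l$ with $\Phi_m(\st(\delta(p)))\neq0$. At $p$, the combination has value $\nu_p(m_2^{k_0}m)\leqslant(2j-1)P\nu_p(g)$. By \eqref{eq:ideal} it is not in $I^{2j}$, which proves the claim.

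Now Lemma \ref{lem:growth}, and Lemma \ref{lem:freiman}(a) applied to $\gamma$, give
\[
(k_0+1)\,\frac{j^n\lambda}{3^nn!}\leqslant(k_0+1)\,|k_2T|\leqslant(2j)^n\lambda.
\]
This contradicts $k_0=6^nn!$.
\end{proof}

\subsection{A chart containing both points}
Fix $\eta$ as in Lemma \ref{lem:gap}. For $\varepsilon>0$ we define the semialgebraic sets
\begin{align*}
\Omega_\varepsilon&=\{\zeta\colon\zeta_1,\dots,\zeta_n>0,\ \ \zeta^\xi<\varepsilon\text{ for all }\xi\in\mcP\},\\
U_\varepsilon&=\{p\colon e_\tau(p)>0\text{ for all }\tau,\ \ |\delta(p)-1|<\eta\text{ for all }\delta,\ \ u(p)\in\Omega_\varepsilon\}.
\end{align*}
The open cone $\{w\in\RR^n\colon\langle\xi,w\rangle>0\text{ for all }\xi\in\mcP\}$ contains $\nu_a(u)$. So for real $\varepsilon$ the set $\Omega_\varepsilon\subseteq\RR^n$ is nonempty. It is convex in logarithmic coordinates, hence connected.

\begin{lemma}\label{lem:chart}
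For some real $\varepsilon>0$, the map $u\colon U_\varepsilon\to\Omega_\varepsilon$ is a homeomorphism.
\end{lemma}
\begin{proof}
We first show that it is a covering. Consider the following statement about $\varepsilon$: if $e_\tau(p)>0$ for all $\tau$, $|\delta(p)-1|\leqslant\eta$ for all $\delta$, and $u(p)\in\Omega_\varepsilon$, then $p\in U_\varepsilon$ and $\Jac(u)(p)\neq0$. By Lemma \ref{lem:gap} and \eqref{eq:nonzero}, it holds over $\FF$ for $\varepsilon=t$. By transfer, it holds over $\RR$ for some $\varepsilon>0$, which we fix. Then $u$ is a local diffeomorphism on the open set $U_\varepsilon$.

On the preimage of a compact subset of $\Omega_\varepsilon$, the $e_\tau$ lie between two positive constants by Lemma \ref{lem:freiman}(b). The basis elements of $N_P(a)$ are then bounded there, and so are the coordinates $x_i$. By the statement above, this preimage is closed in $\RR^n$. Hence $u\colon U_\varepsilon\to\Omega_\varepsilon$ is proper, and it is a finite covering. It has at least one sheet, because $a\in U_\varepsilon(\FF)$.

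Suppose it has at least two sheets. Choose $w$ in the cone above, with coordinates linearly independent over $\QQ$, and put $\zeta=(t^{w_1},\dots,t^{w_n})\in\Omega_\varepsilon(\FF)$. By transfer there are $p\neq p'$ in $U_\varepsilon(\FF)$ with $u(p)=u(p')=\zeta$. Both are admissible. The $\zeta_j$ are algebraically independent over $\RR$. So no nonzero polynomial vanishes at $p$ or $p'$, and the coordinates of both points are algebraic over $\RR(\zeta)$. Take $l$ with $p_l\neq p'_l$, and a nonzero $\Phi\in\RR[\zeta][X]$ which has both as roots. By Thom's lemma, some derivative of $\Phi$ has different signs at $p_l$ and $p_l'$. Substituting $u$ for $\zeta$ and $x_l$ for $X$, we obtain $h\in\mcA$ with
\[
h(p)\,h(p')<0.
\]
By \eqref{eq:linear} we have $\nu_p(g)=\nu_{p'}(g)$. Choose $k'$ such that $h\in\mcA_{k'PD}$ and the values of $h$ at $p$ and $p'$ are at most $k'P\nu_p(g)$.

Let $k\geqslant1$ be arbitrary, and let $m$ run through a set of $k$-products with one member for each vector in the sumset $k\,\xi(T)$. By \eqref{eq:linear} and the choice of $w$, these products have pairwise distinct values, which are the same at $p$ and $p'$. So a nontrivial real combination of them has the same sign at $p$ and $p'$, and its value is at most $kP\nu_p(g)$. Suppose that $G+hH\in I^{k+k'+1}$, where $G$ and $H$ are such combinations, not both trivial. Then \eqref{eq:ideal} shows that both are nontrivial and that $G\approx-hH$ at $p$ and at $p'$. This is impossible, since $h$ changes sign. The polynomials $m$ and $hm$ are therefore linearly independent modulo $I^{k+k'+1}$, and Lemma \ref{lem:growth} gives
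\begin{equation}\label{eq:twosheets}
2\,|k\,\xi(T)|\leqslant(k+k'+1)^n\lambda.
\end{equation}

Let $\Pi$ be the convex hull of $\xi(T)$, and let $\Lambda\supseteq\ZZ^n$ be the lattice generated by $\xi(T)$. Normalize the volume so that $\Lambda$ has covolume one. Khovanskii's theorem \cite{Khovanskii} states that, for a finite set which contains $0$ and generates $\Lambda$, the size of the $k$-fold sumset is asymptotic to $k^n$ times the volume of the convex hull. Letting $k\to\infty$ in \eqref{eq:twosheets}, we get $2\vol(\Pi)\leqslant\lambda$.

On the other hand, $u_j^{2n^2}\in W_P(a)$ and $2n^2\leqslant k_1$. So $\xi(T)$ contains $0$ and $2n^2$ times each standard basis vector, and hence $[0,1]^n\subseteq\frac1{2n}\Pi$. The cube $[0,1]^n$ contains a fundamental domain of $\Lambda$. Its translates by the $\lambda$ points of $\xi(T)$ are disjoint and lie in $(1+\frac1{2n})\Pi$. Thus
\[
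\lambda\leqslant\Bigl(1+\frac1{2n}\Bigr)^n\vol(\Pi)<2\vol(\Pi),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Let $\varepsilon$ be as in Lemma \ref{lem:chart}. Then $a,b\in U_\varepsilon(\FF)$, and $u\colon U_\varepsilon(\FF)\to\Omega_\varepsilon(\FF)$ is a semialgebraic homeomorphism. Choose an infinitesimal $\varepsilon'>0$ such that $u(a)$ and $u(b)$ lie in $\Omega_{\varepsilon'}\subseteq\FF^n$. By Hardt's theorem and transfer, $\Omega_{\varepsilon'}$ is semialgebraically path connected. A path in it from $u(a)$ to $u(b)$ lifts to a path in $U_\varepsilon(\FF)$ from $a$ to $b$. The points of the lift are admissible, hence strictly admissible by Lemma \ref{lem:gap}. We conclude by \eqref{eq:nonzero}.
\end{proof}

\section{Moving points along curves}\label{sec:moving}
This section is devoted to points which are not stable. We move such a point along an algebraic curve until a new value appears. The main result is Proposition \ref{prop:move}, which says that this can be done for $a$ and $b$ simultaneously.

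Let $a$ be bounded, with gauge $(g,D)$. Take $F_1,\dots,F_{n-1}\in\mcA$ and a coordinate $y\in\{x_1,\dots,x_n\}$, and put
\[
v(h)=\Jac(F_1,\dots,F_{n-1},h),\qquad J=v(y),\qquad\partial=v/J.
\]
We assume that, for some integer $\ell\geqslant1$,
\begin{equation}\label{eq:level}
J\in W_\ell(a),\qquad\deg v(h)\leqslant\deg h+\ell D\quad\text{for all }h\in\mcA.
\end{equation}
Thus $\partial$ is differentiation with respect to $y$ along
\[
Y=\{p\in\FF[\ii]^n\colon F_j(p)=F_j(a)\text{ for all }j\},
\]
and $J^{2j}\partial^jh$ is a polynomial of degree at most $\deg h+2j\ell D$. We also fix an integer $R\geqslant2$ and put
\begin{equation}\label{eq:MLQ}
M=(R+2)^n+1,\qquad L=2M\ell,\qquad Q=RL.
\end{equation}

Let $\mcH\subseteq W_L(a)$ consist of $J$, $g^L$, one element for each value on $W_L(a)$, and the polynomials $g^L+h$ for $h$ in a basis of $N_L(a)$. This set spans $\mcA_{LD}$. We say that $p\in Y$ is \emph{close} to $a$ if $h(p)\approx h(a)$ for all $h\in\mcH$. In that case $p$ is bounded, $\nu_p(h)>L\nu_a(g)$ for $h\in N_L(a)$, and $h(p)\approx h(a)$ for all $h\in W_L(a)$.

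\subsection{A bound on orders of vanishing}
Choose a countable divisible group $\Gamma$ with $a\in\FF_\Gamma^n$. For a real number $\varepsilon\notin\Gamma$, let $\EE=\FF_{\Gamma+\QQ\varepsilon}$. If $\psi\in\EE[\ii]$ is nonzero, then $\nu(\psi)=\gamma+q\varepsilon$ for unique $\gamma\in\Gamma$ and $q\in\QQ$, and we call $\ex(\psi)=q$ the \emph{exponent} of $\psi$. The rule $t^{\gamma+q\varepsilon}\mapsto q\,t^{\gamma+q\varepsilon}$, applied term by term, defines a derivation $\Delta$ of $\EE[\ii]$ which vanishes on $\FF_\Gamma[\ii]$. Directly from the definition,
\begin{enumerate}[(E1)]
\item if $\ex(\psi)\neq0$, then $\Delta\psi\approx\ex(\psi)\,\psi$;
\item $\nu(\Delta\psi)\geqslant\nu(\psi)$, and $\ex(\Delta\psi)\neq0$ whenever $\Delta\psi\neq0$.
\end{enumerate}
Let $p\in\EE[\ii]^n$ be close to $a$, and put $z=y(p)-y(a)$. The vector $\Delta p$ is annihilated by the differentials of the $F_j$ at $p$, and its $y$-coordinate is $\Delta z$. Since $J(p)\neq0$, we get the chain rule
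\begin{equation}\label{eq:chain}
\Delta\bigl(h(p)\bigr)=(\partial h)(p)\,\Delta z\qquad\text{for all }h\in\mcA[1/J].
\end{equation}

\begin{lemma}\label{lem:exponent}
With $p$ and $z$ as above, let $\psi=h(p)-c$, where $h\in\mcA_{QD}$ and $c\in\FF_\Gamma$. Suppose that $\nu(\psi)\leqslant Q\nu_a(g)$ and $\ex(\psi)\neq0$. Then $\Delta z\neq0$, and $\ex(\psi)=m\ex(\Delta z)$ for an integer $m$ with $1\leqslant m\leqslant M$.
\end{lemma}
\begin{proof}
Put $\psi_0=\psi$, and $\psi_j=(\partial^jh)(p)$ for $j\geqslant1$. Then $\Delta\psi_j=\psi_{j+1}\Delta z$ by \eqref{eq:chain}. Since $\Delta\psi_0\ne0$, we have $\Delta z\neq0$. By (E2), the exponent $\mu=\ex(\Delta z)$ is nonzero and $\nu(\Delta z)\geqslant0$. If the conclusion fails, then (E1) and induction give
\[
\ex(\psi_j)=\ex(\psi)-j\mu,\qquad\nu(\psi_j)\leqslant\nu(\psi)\qquad\text{for }0\leqslant j\leqslant M.
\]
Let $e_1,\dots,e_\lambda$ represent the values on $W_L(a)$. The $M\lambda$ polynomials $e_iJ^{2M}\partial^jh$, with $1\leqslant j\leqslant M$, have degree at most $(R+2)LD$. Their values at $p$ are at most $(R+2)L\nu_a(g)$. These values are pairwise distinct, since the exponent determines $j$, and the value then determines $i$. If $I$ is the ideal generated by $N_L(a)$, every element of $I^{R+2}$ has value greater than $(R+2)L\nu_a(g)$ at $p$. So our polynomials are linearly independent modulo $I^{R+2}$. Lemma \ref{lem:growth} gives $M\leqslant(R+2)^n$, contradicting \eqref{eq:MLQ}.
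\end{proof}

\subsection{Moving one point}
For $k\geqslant1$ we define
\[
\sigma_k(a)=\max\{\nu_a(h)-\nu_a(\partial h)\colon h\in W_k(a)\}.
\]
The maximum exists because only finitely many values occur, and it is nondecreasing in $k$. Taking $h=y+c$ for a large real $c$ gives the first inequality below, and the boundedness of $v(h)(a)$ gives the second:
\begin{equation}\label{eq:sigma}
0\leqslant\sigma_k(a)\leqslant(k+\ell)\,\nu_a(g).
\end{equation}
To first order, the elements of $W_k(a)$ do not change when $y$ is increased by $t^\sigma$ with $\sigma>\sigma_k(a)$. In principle the curve could have a branch point much nearer to $a$ which derivatives of low order do not detect. The next lemma excludes this.

\begin{lemma}\label{lem:moveone}
Let $\sigma>\sigma_{2L}(a)$ be a real number outside $\Gamma$. There is a semialgebraic path in $\FF^n$, made of points close to $a$, from $a$ to a point $a_\sigma$ such that
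\begin{equation}\label{eq:taylor}
h(a_\sigma)=\sum_{j\geqslant0}\frac{(\partial^jh)(a)}{j!}\,t^{j\sigma}\qquad\text{for all }h\in\mcA.
\end{equation}
The series converges for $\nu$, and its nonzero terms have distinct orders. If $h\in W_Q(a_\sigma)$, then the term of least order has index $j\leqslant M$.
\end{lemma}
\begin{proof}
Write $\sigma_0=\sigma_{2L}(a)$. We first show that
\begin{equation}\label{eq:derivatives}
\nu_a(\partial^jh)\geqslant\nu_a(h)-j\sigma_0\qquad\text{for }h\in W_L(a)\text{ and }0\leqslant j\leqslant M.
\end{equation}
Every $H\in\mcA_{2LD}$ satisfies $\nu_a(\partial H)\geqslant\min\{\nu_a(H),2L\nu_a(g)\}-\sigma_0$; for $H\in N_{2L}(a)$, apply the definition of $\sigma_0$ to $g^{2L}$ and $g^{2L}+H$. The polynomials $H_j=J^{2j}\partial^jh$ lie in $\mcA_{2LD}$ for $j\leqslant M$, and
\[
H_{j+1}=J^2\,\partial H_j-2j\,JH_j\,\partial J.
\]
The numbers $\nu_a(h)+2j\nu_a(J)-j\sigma_0$ are at most $2L\nu_a(g)$. By induction they are lower bounds for $\nu_a(H_j)$, which is \eqref{eq:derivatives}.

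Choose $\varepsilon\notin\Gamma$ with $0<\varepsilon<\min\{\sigma-\sigma_0,\nu_a(g)\}$, and put $\eta=t^\varepsilon$. We apply Lemma \ref{lem:branch} over the field $\EE$. It provides a branch $z\mapsto\bp(z)$ of $Y$ through $a$ on a disc of radius $\rho(\eta)$, all of whose points are close to $a$. It also provides an extremal pair $(h,z)$ for $\eta$. This means that $h\in\mcH$, $|z|=\rho(\eta)$, and $\psi=h(\bp(z))-h(a)$ has modulus $\eta|h(a)|$. So $\ex(\psi)=1$ and $\nu(\psi)\leqslant(L+1)\nu_a(g)$. By Lemma \ref{lem:exponent},
\[
\ex(\Delta z)=1/m\qquad\text{for an integer }m\text{ with }1\leqslant m\leqslant M.
\]
By \eqref{eq:chain} and (E1), the index of the pair is $\iota=z\,(\partial h)(\bp(z))/\psi\approx z/\Delta z$. In particular $\iota\ne0$, so $\iota>0$.

For real $c>0$, let $\omega_c$ be the automorphism of $\EE[\ii]$ given term by term by $t^{\gamma+q\varepsilon}\mapsto c^qt^{\gamma+q\varepsilon}$. It preserves the ordered field $\EE$, fixes $a$, and satisfies $\omega_c(\psi')\approx c^{\ex(\psi')}\psi'$ for $\psi'\neq0$. Hence $(h,\omega_2(z))$ is extremal for $2\eta$, and its index is $\omega_2(\iota)$. By Lemma \ref{lem:branch}(c) we have $\omega_2(\iota)\geqslant\iota$, so $\ex(\iota)\geqslant0$. This means $\ex(z)\geqslant1/m>0$, and then (E1) gives $\ex(z)=\ex(\Delta z)=1/m$. It follows that
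\[
\rho(4^m\eta)=\omega_{4^m}\bigl(\rho(\eta)\bigr)\approx4\rho(\eta).
\]
We now apply Lemma \ref{lem:branch}(d) on the disc of radius $\rho(4^m\eta)$, with $B=4^m\eta|h(a)|$ and $q\approx1/4$. Since $Bq^{m+1}/(1-q)\approx|\psi|/3$, we obtain
\[
\Bigl|\psi-\sum_{j=1}^m\frac{(\partial^jh)(a)}{j!}z^j\Bigr|\leqslant\frac12|\psi|.
\]
So $\nu_a(\partial^jh)+j\nu(z)\leqslant\nu_a(h)+\varepsilon$ for some $j$ with $1\leqslant j\leqslant m$. By \eqref{eq:derivatives},
\[
\nu\bigl(\rho(\eta)\bigr)=\nu(z)\leqslant\sigma_0+\varepsilon<\sigma.
\]

Thus $t^\sigma/\rho(\eta)$ is infinitesimal. We extend the branch to $\FF$, restrict it to the interval $[0,t^\sigma]$, and put $a_\sigma=\bp(t^\sigma)$. Each polynomial is bounded on the branch by a real constant, so Lemma \ref{lem:branch}(d) gives \eqref{eq:taylor}. The $j$-th term, if nonzero, has order in $\Gamma+j\sigma$, so the orders are distinct. Since $J(a_\sigma)\neq0$, the coordinates of $a_\sigma$ are algebraic over $\FF_\Gamma(t^\sigma)$, and they lie in $\FF_{\Gamma+\QQ\sigma}$. The last claim is now Lemma \ref{lem:exponent}, with $\sigma$ in place of $\varepsilon$, $z=t^\sigma$ and $c=0$.
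\end{proof}

\begin{example}
For the point $a=(t,0)$ of Example \ref{ex:stable}, take $F_1=x_1$ and $y=x_2$. The polynomial $x_1^k+x_2$ shows that $\sigma_k(a)=k$, which increases strictly with $k$. For irrational $\sigma$, the move leads to $a_\sigma=(t,t^\sigma)$, where the values span a space of dimension two over $\QQ$.\hfill$\diamond$
\end{example}

\subsection{Moving two points}
\begin{proposition}\label{prop:move}
Let $K$ be an integer with $2L\leqslant K\leqslant Q$, and put $B=Q+L+M(K+\ell)$. Suppose that $a\sim_{2MB}b$ and $\sigma_K(a)>\sigma_{2L}(a)$. Then there are bounded points $a',b'\in\FF^n$, for which $(g,D)$ is a gauge, such that
\begin{enumerate}[(a)]
\item $a$ is joined to $a'$, $b$ is joined to $b'$, and $W_1(a')=W_1(a)$;
\item $a'\sim_Qb'$;
\item the $\QQ$-span of $\nu_{a'}(W_K(a'))$ strictly contains the $\QQ$-span of $\nu_a(W_1(a))$.
\end{enumerate}
\end{proposition}
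\begin{proof}
By Lemma \ref{lem:agree}, assumption \eqref{eq:level} also holds at $b$. Enlarge $\Gamma$ so that $a,b\in\FF_\Gamma^n$. Consider the finite set
\[
\Sigma_a=\Bigl\{\frac{\nu_a(h)-\nu_a(h')}{j}\colon h,h'\in W_B(a),\ 1\leqslant j\leqslant M\Bigr\}\subseteq\Gamma,
\]
and define $\Sigma_b$ in the same way. After clearing denominators, comparing two elements of $\Sigma_a$ amounts to comparing the values of two elements of $W_{2MB}(a)$. So, by Lemma \ref{lem:agree}, replacing $\nu_a$ by $\nu_b$ gives an order-preserving bijection $\Sigma_a\to\Sigma_b$. For $k\leqslant K$, the number $\sigma_k(a)$ is the largest difference $\nu_a(hJ)-\nu_a(v(h))$ with $h\in W_k(a)$. As it is nonnegative, it suffices to consider those $h$ with $v(h)\in W_B(a)$, and the same holds at $b$. Hence the bijection sends $\sigma_k(a)$ to $\sigma_k(b)$.

Choose $\sigma\notin\Gamma$ with $\sigma_{2L}(a)<\sigma<\sigma_K(a)$. Then choose $\sigma'\notin\Gamma$ in the gap of $\Sigma_b$ which corresponds to the gap of $\Sigma_a$ containing $\sigma$. In particular $\sigma_{2L}(b)<\sigma'<\sigma_K(b)$. Let $a'=a_\sigma$ and $b'=b_{\sigma'}$ be given by Lemma \ref{lem:moveone}. Then (a) holds.

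To prove (b), let $h\in W_Q(a')$, and put $H_j=J^{2M}\partial^jh\in\mcA_{(Q+L)D}$ for $0\leqslant j\leqslant M$. Let $m\leqslant M$ be the index of the term of least order in \eqref{eq:taylor}. Then
\begin{align}
\nu_a(H_m)+m\sigma&\leqslant\nu_a(J^{2M}g^Q),\label{eq:first}\\
\nu_a(H_m)+m\sigma&<\nu_a(H_j)+j\sigma\qquad\text{for }j\leqslant M,\ j\neq m.\label{eq:second}
\end{align}
As $\sigma>0$, we get $H_m\in W_{Q+L}(a)$. Both inequalities remain true with $b$ and $\sigma'$ in place of $a$ and $\sigma$. For \eqref{eq:first}, and for \eqref{eq:second} when $H_j\in W_B(a)$, this follows from Lemma \ref{lem:agree} and the choice of $\sigma'$. If $H_j\notin W_B(a)$, then \eqref{eq:sigma} gives
\[
\nu_b(H_j)>B\nu_b(g)\geqslant\nu_b(H_m)+m\sigma'.
\]
The first inequality at $b$ shows that $h\in W_Q(b')$. By Lemma \ref{lem:moveone}, the term of least order in the series for $h(b')$ has index at most $M$, and by the second inequality this index is $m$. Therefore $h(a')$, $H_m(a)$, $H_m(b)$ and $h(b')$ all have the same sign.

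For (c), take $h\in W_K(a)$ with $\nu_a(h)-\nu_a(\partial h)=\sigma_K(a)>\sigma$. In \eqref{eq:taylor}, the term with $j=1$ has smaller order than the term with $j=0$. So $h\in W_K(a')$ and $\nu_{a'}(h)\notin\Gamma$. The elements of $W_1(a)$ have the same values at $a$ and $a'$, and these values lie in $\Gamma$.
\end{proof}

\section{The connectedness theorem}\label{sec:proof}
In this section we prove Theorem \ref{thm:main}, and then remove the assumption that the points are bounded.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call the dimension of the $\QQ$-span of $\nu_a(W_1(a))$ the \emph{rank} of $(a,g,D)$. It is at least $1$. It is at most $n$, since polynomials whose values are independent over $\QQ$ are algebraically independent. We show by descending induction on $q$ that there is an integer $\kappa_q$, depending only on $n$ and $q$, for which the theorem holds whenever the rank is at least $q$. For $q=n+1$ there is nothing to prove, and we put $\kappa_{n+1}=1$. At the end we take $\kappa=\kappa_1$.

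Suppose $\kappa_{q+1}$ is given. With $k_3$ as in \eqref{eq:constants}, define, for decreasing $i$,
\[
R_n=3k_3\kappa_{q+1},\qquad M_i=(R_i+2)^n+1,\qquad R_{i-1}=6M_iR_i,
\]
and then, for increasing $i$,
\[
\ell_1=1,\qquad L_i=2M_i\ell_i,\qquad\ell_{i+1}=3L_i.
\]
Put $K=k_3\ell_{n+1}$ and $Q=\kappa_{q+1}K$. Then $Q=R_iL_i$ and $2L_i\leqslant K\leqslant Q$ for $1\leqslant i\leqslant n$. We set
\[
B_i=Q+L_i+M_i(K+\ell_i),\qquad\kappa_q=\max_{1\leqslant i\leqslant n}2M_iB_i.
\]

Assume that the rank is at least $q$ and that $a\sim_{\kappa_q}b$. We try to construct the data of Definition \ref{def:stable} in $n$ steps. At the beginning of step $i$ we have $u_1,\dots,u_{i-1}\in W_{\ell_i}(a)$ such that
\begin{equation}\label{eq:invariant}
\sum_{j<i}\deg u_j\leqslant\ell_iD,\qquad J_i=\Jac(u_1,\dots,u_{i-1},x_i,\dots,x_n)\in W_{\ell_i}(a).
\end{equation}
This holds for $i=1$, where $J_1=1$. We apply Section \ref{sec:moving} with $y=x_i$, with $u_1,\dots,u_{i-1},x_{i+1},\dots,x_n$ as the polynomials $F_j$, and with $\ell=\ell_i$ and $R=R_i$. Then $J=\pm J_i$, and \eqref{eq:level} follows from \eqref{eq:invariant}. Let $\partial_i$ be the resulting derivation, and compute the numbers $\sigma_k(a)$ with respect to it. There are two cases.

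Suppose $\sigma_K(a)>\sigma_{2L_i}(a)$, and take $a',b'$ from Proposition \ref{prop:move}. For the gauge $(g^K,KD)$, the point $a'$ has rank at least $q+1$, and $a'\sim_{\kappa_{q+1}}b'$. By induction there is a path from $a'$ to $b'$ on which no element of $W_K(a')\supseteq W_1(a)$ vanishes. Since $W_1(b)=W_1(a)$, the three paths together join $a$ to $b$, and we are done.

Suppose $\sigma_K(a)=\sigma_{2L_i}(a)$. Choose $u_i\in W_{2L_i}(a)$ with $\nu_a(u_i)-\nu_a(\partial_iu_i)=\sigma_K(a)\geqslant0$. Since $J_{i+1}=J_i\,\partial_iu_i$ and $\ell_i+2L_i\leqslant\ell_{i+1}$, condition \eqref{eq:invariant} holds for $i+1$. Define $\theta_i\in\FF^n$ by
\[
\theta_ih=\frac{u_i(a)}{(\partial_iu_i)(a)}\,(\partial_ih)(a).
\]
It satisfies (S1), by the definition of $\sigma_K(a)$. Moreover $\theta_iu_i=u_i(a)$, and $\theta_iu_j=0$ for $j<i$. We continue with step $i+1$.

If the second case occurs at all $n$ steps, then the matrix in (S2) is triangular with ones on the diagonal. So $a$ is $(\ell_{n+1},K)$-stable. As $\kappa_q\geqslant K$, Proposition \ref{prop:stable} shows that $a$ is joined to $b$.
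\end{proof}

From now on, $\kappa$ denotes the constant of Theorem \ref{thm:main}.

\begin{corollary}\label{cor:general}
Let $a,b\in\FF^n$, and let $g\in\mcA$ satisfy $g(a)\neq0$ and $\deg g<D$. Suppose that every $h\in\mcA_{\kappa D}$ with $\nu_a(h)\leqslant\kappa\nu_a(g)$ has the same sign at $a$ and $b$. Then there is a semialgebraic path from $a$ to $b$ on which no $h\in\mcA_D$ with $\nu_a(h)\leqslant\nu_a(g)$ vanishes.
\end{corollary}
\begin{proof}
Suppose first that $a$ is bounded. If $\nu_a(g)>0$, this is Theorem \ref{thm:main} for the gauge $(\pm g,D)$. If $\nu_a(g)=0$, the hypothesis applies to $x_i-c$ for every real $c\neq\st(a_i)$. So $b-a$ is infinitesimal, and the straight segment will do.

Otherwise, we may assume that $\nu(a_1)=\min_i\nu(a_i)<0$. The hypothesis applies to $g^\kappa$ and $x_1g^\kappa$, so $a_1$ and $b_1$ have the same sign. Consider the involution $\pi(x)=(1/x_1,x_2/x_1,\dots,x_n/x_1)$ of $\{x_1\neq0\}$. For every $m$, the map $h\mapsto h^{(m)}=x_1^m\,(h\circ\pi)$ is a bijection of $\mcA_m$, and $h^{(m)}(\pi(p))=h(p)/p_1^m$. The point $\pi(a)$ is bounded, and its first coordinate is infinitesimal. Since $\deg g<D$, the polynomial $g^{(D)}$ is divisible by $x_1$. Hence $(\pm g^{(D)},D)$ is a gauge for $\pi(a)$, and the hypothesis says that $\pi(a)\sim_\kappa\pi(b)$. The path given by Theorem \ref{thm:main} avoids the zeros of $g^{(D)}$, hence the hyperplane $x_1=0$. Its image under $\pi$ is the required path.
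\end{proof}

\section{Splines and connected components}\label{sec:applications}
We now deduce the theorems stated in the introduction. We use that $\Sper\mcA$ is compact in the constructible topology. We also use that, if $S\subseteq\RR^n$ is semialgebraic, a semialgebraic path in $S(\FF)$ stays in $C(\FF)$ for a single connected component $C$ of $S$.

\subsection{Max--min representation of smooth splines}
Let $f$ be a spline of degree at most $d$, and let $f_1,\dots,f_N\in\mcA_d$ be the distinct polynomials which define it. We call \emph{cells} the connected components of the complement of the zeros of $\prod_{i<j}(f_i-f_j)$. By continuity, $f$ agrees with a single polynomial $f_Z$ on the closure $\overline Z$ of a cell $Z$, and these closures cover $\RR^n$. Let $\mcW\subseteq\mcA_d$ be the set of irreducible factors of the $f_i-f_j$, up to scalars.

The next lemma rests on the usual algebraic criterion for $C^r$-continuity; see \cite{Billera} for flat walls and \cite{DSS,MMVY} for curved ones. We include the short proof.

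\begin{lemma}\label{lem:jumps}
Suppose $f$ is of class $C^r$, and let $\mcW_0\subseteq\mcW$. If two cells $Z,Z'$ lie in the same connected component $C$ of $\{\prod_{w\in\mcW_0}w\neq0\}$, then $f_Z-f_{Z'}$ is a sum of polynomials in $\mcA_d$, each divisible by $w^{r+1}$ for some $w\in\mcW\setminus\mcW_0$.
\end{lemma}
\begin{proof}
Let $X$ be the set of points where two elements of $\mcW$ vanish, or where some $w\in\mcW$ vanishes together with its gradient. It is algebraic of codimension at least two, so $C\setminus X$ is connected. Join $Z$ to $Z'$ in $C\setminus X$ by a path which crosses the hypersurfaces $\{w=0\}$ transversally and finitely many times. Each crossing belongs to some $w\notin\mcW_0$. The jump of $f$ at this crossing vanishes, with all its derivatives of order at most $r$, on a smooth $(n-1)$-dimensional piece of $\{w=0\}$. If the jump is nonzero, write it as $w^jh$ with $w\nmid h$. As $w$ is irreducible, $h$ is nonzero at some point of this piece. The $j$-th normal derivative of $w^jh$ is nonzero at that point, so $j\geqslant r+1$.
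\end{proof}

The reduction to pairs of points in the following proof is due to Madden \cite{Madden}, and the use of connectedness follows \cite[Section 2]{LMSS09}.

\begin{proof}[Proof of Theorem \ref{thm:PB}]
Let $f$ be of class $C^{\kappa-1}$, and put $D=3d+1$. Take $\alpha,\beta\in\Sper\mcA$, and cells $Z,Z'$ such that $\alpha$ and $\beta$ lie in the constructible sets associated to $\overline Z$ and $\overline{Z'}$, respectively. We claim that there is $h_{\alpha\beta}\in\mcA_{\kappa D}$ with
\begin{equation}\label{eq:pair}
h_{\alpha\beta}(\alpha)\geqslant f_Z(\alpha),\qquad h_{\alpha\beta}(\beta)\leqslant f_{Z'}(\beta).
\end{equation}
By Lemma \ref{lem:realize}, there are $a\in\overline Z(\FF)$ and $b\in\overline{Z'}(\FF)$ which give the same signs on $\mcA_{\kappa D}$ as $\alpha$ and $\beta$. Put $\varphi=f_Z-f_{Z'}$. It suffices to find $h\in\mcA_{\kappa D}$ with $h(a)\geqslant\varphi(a)$ and $h(b)\leqslant0$, since then $f_{Z'}+h$ satisfies \eqref{eq:pair}.

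Suppose there is no such $h$. Then $\varphi(a)>0$. If $h\in\mcA_{\kappa D}$ satisfies $h(a)>0$ and $\nu_a(h)\leqslant\nu_a(\varphi)$, then a positive real multiple of $h(a)$ exceeds $\varphi(a)$, so $h(b)>0$. Hence
\begin{equation}\label{eq:samesign}
\text{every }h\in\mcA_{\kappa D}\text{ with }\nu_a(h)\leqslant\nu_a(\varphi)\text{ has the same sign at }a\text{ and }b.
\end{equation}
For $w\in\mcW$, let $\hat w=w\,(1+x_1^2+\dots+x_n^2)^d$, which has degree less than $D$. Every multiple of $w^\kappa$ in $\mcA_d$ has value at least $\kappa\nu_a(\hat w)$ at $a$. Put
\[
\mcW_0=\{w\in\mcW\colon\kappa\nu_a(\hat w)\leqslant\nu_a(\varphi)\}.
\]
Then $a$ and $b$ lie in $C(\FF)$ for one component $C$ of $\{\prod_{w\in\mcW_0}w\neq0\}$. This is clear if $\mcW_0$ is empty. Otherwise it follows from \eqref{eq:samesign} and Corollary \ref{cor:general}, where $g$ is a polynomial $\hat w$ of largest value with $w\in\mcW_0$. The open set $C$ meets $\overline Z$ and $\overline{Z'}$, so it contains $Z$ and $Z'$. By Lemma \ref{lem:jumps}, $\varphi$ is a sum of polynomials whose values at $a$ are greater than $\nu_a(\varphi)$. This is absurd, and the claim follows.

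Fix $\alpha$. By \eqref{eq:pair}, the constructible sets associated to $\{h_{\alpha\beta}\leqslant f\}$ cover $\Sper\mcA$ as $\beta$ varies. Choose a finite subcover, and let $F_\alpha$ be the minimum of the corresponding polynomials $h_{\alpha\beta}$. Then $F_\alpha\leqslant f$ on $\RR^n$, and the constructible set associated to $\{F_\alpha\geqslant f\}$ contains $\alpha$. Finitely many of these sets cover $\Sper\mcA$, and $f$ is the maximum of the corresponding $F_\alpha$. Finally, $\kappa D\leqslant4\kappa d$.
\end{proof}

\subsection{Description of connected components}
\begin{proof}[Proof of Theorem \ref{thm:components}]
Let $C$ be a component of $\{g_1\cdots g_s\neq0\}$, and put $D=d+1\leqslant 2d$. Suppose that $\alpha\in\widetilde C$ and $\beta\notin\widetilde C$ give the same signs on $\mcA_{\kappa D}$. By Lemma \ref{lem:realize}, the same is true of two points $a\in C(\FF)$ and $b\notin C(\FF)$. This contradicts Corollary \ref{cor:general}, applied to a polynomial $g_i$ of largest value at $a$. So for each pair $\alpha\in\widetilde C$, $\beta\notin\widetilde C$, there is a sign condition on one element of $\mcA_{\kappa D}$ which holds at $\alpha$ and fails at $\beta$. By compactness, for fixed $\alpha$ a finite conjunction of these conditions defines a subset of $C$. By compactness again, finitely many such subsets cover $C$.
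\end{proof}

\subsection{Separating ideals}
Recall from \cite{Madden} that the \emph{separating ideal} $\langle\alpha,\beta\rangle$ of $\alpha,\beta\in\Sper\mcA$ is generated by all $h$ with $h(\alpha)\geqslant0\geqslant h(\beta)$. The connectedness conjecture of \cite{LMSS09} is the following statement with $1$ in place of $\kappa$. It implies the Pierce--Birkhoff conjecture, so by \cite{LLR} some exponent is needed in general.

\begin{corollary}\label{cor:connectedness}
If $g_1^\kappa,\dots,g_s^\kappa\notin\langle\alpha,\beta\rangle$, then $\alpha$ and $\beta$ lie in the same connected component of $\Sper\mcA\setminus\{g_1\cdots g_s=0\}$.
\end{corollary}
\begin{proof}
No $g_i$ lies in $\langle\alpha,\beta\rangle$, so we may assume that all of them are positive at $\alpha$ and $\beta$. The components in question are the sets $\widetilde C$, where $C$ is a component of $\{g_1\cdots g_s\neq0\}$. Say $\alpha\in\widetilde C$ and $\beta\in\widetilde{C'}$. Take $D>\max\deg g_i$, and use Lemma \ref{lem:realize} to choose $a\in C(\FF)$ and $b\in C'(\FF)$ with the same signs on $\mcA_{\kappa D}$ as $\alpha$ and $\beta$. Let $g$ be a polynomial $g_i$ of largest value at $a$. Suppose that $h\in\mcA_{\kappa D}$ satisfies $\nu_a(h)\leqslant\kappa\nu_a(g)$ and $h(a)>0\geqslant h(b)$. Then both $h$ and $h-cg^\kappa$ lie in $\langle\alpha,\beta\rangle$ for a small real $c>0$, and so does $g^\kappa$, a contradiction. Hence Corollary \ref{cor:general} applies, and $C=C'$.
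\end{proof}

\section{Concluding remarks}\label{sec:conclusions}
We have shown that, in each dimension, the Pierce--Birkhoff conjecture can fail only for splines of bounded smoothness. The order of smoothness which suffices does not depend on the degree of the spline, on the number of pieces, or on the singularities of the walls. The proof does not resolve these singularities. It only counts values, by means of Lemma \ref{lem:growth}.

The constant $\kappa(n)$ is given by the recursion in Section \ref{sec:proof}. It is very large, and we have made no attempt to reduce it. By \cite{Mahe84} no smoothness is needed for $n\leqslant2$, so the least admissible order is much smaller than $\kappa(n)-1$ at least in these cases. We do not determine this order for any $n\geqslant3$. In particular, our results do not decide the conjecture for continuous splines in three variables.

The number of polynomials in Theorems \ref{thm:PB} and \ref{thm:components} comes from a compactness argument, which gives no explicit bound. It would be of interest to bound this number while keeping the degrees linear in $d$, and to extend Theorem \ref{thm:components} to sets defined by equations as well as inequalities.

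\appendix
\section{Branches of algebraic curves}\label{app:branches}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
We keep the polynomials $F_1,\dots,F_{n-1}$, $y$, $J$ and the derivation $\partial$ of Section \ref{sec:moving}. Let $\mcH\subseteq\mcA$ be a finite set which contains $J$ and whose span contains $x_1,\dots,x_n$. Let $\KK\supseteq\RR$ be a real closed field, let $a\in\KK^n$ be a point at which no element of $\mcH$ vanishes, and put $Y=\{p\in\KK[\ii]^n\colon F_j(p)=F_j(a)\text{ for all }j\}$.

\begin{lemma}\label{lem:branch}
For each $\eta\in\KK$ with $0<\eta<1$, there are a radius $\rho(\eta)>0$ and a continuous map $\bp$ from the disc $\{|z|\leqslant\rho(\eta)\}\subseteq\KK[\ii]$ to $Y$, with $\bp(0)=a$ and $y(\bp(z))=y(a)+z$. They are given by semialgebraic functions of $(a,\eta,z)$ which are defined over $\RR$ and do not depend on $\KK$, and they have the following properties.
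\begin{enumerate}[(a)]
\item The function $\rho$ is increasing, the maps $\bp$ for different $\eta$ agree, and $\bp(z)\in\KK^n$ for $z\in\KK$.
\item For $h\in\mcH$ we have $|h(\bp(z))-h(a)|\leqslant\eta|h(a)|$ on the disc. Equality holds for some $h\in\mcH$ and some $z$ with $|z|=\rho(\eta)$. We call such a pair $(h,z)$ \emph{extremal for $\eta$}.
\item The \emph{index} $\iota(h,z)=z\,(\partial h)(\bp(z))/\bigl(h(\bp(z))-h(a)\bigr)$ of an extremal pair is a nonnegative element of $\KK$. If $(h,z)$ is extremal for $\eta$ and $(h',z')$ is extremal for $\eta'>\eta$, then $\iota(h,z)\leqslant\iota(h',z')$.
\item If $h\in\mcA$ and $|h(\bp(z))-h(a)|\leqslant B$ on the disc, then for $m\geqslant0$ and $|z|=q\rho(\eta)$ with $q<1$,
\[
\Bigl|h(\bp(z))-\sum_{j=0}^m\frac{(\partial^jh)(a)}{j!}z^j\Bigr|\leqslant\frac{Bq^{m+1}}{1-q}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $\KK=\RR$. The set of $p\in Y$ with $|h(p)-h(a)|\leqslant\eta|h(a)|$ for all $h\in\mcH$ is compact, and $J$ does not vanish on it. So $y\colon Y\to\mathbb C$ is locally biholomorphic at each of its points. Let $\bp$ be the local inverse of $y-y(a)$ at $a$, and put $\phi_h=h\circ\bp/h(a)-1$. Define $\rho(\eta)$ as the supremum of the radii of the open discs about $0$ to which $\bp$ extends holomorphically with $|\phi_h|<\eta$ for all $h\in\mcH$. It is finite and positive.

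At a boundary point of this disc, the cluster set of $\bp$ is connected. It lies in a fiber of $y$ on the compact set above, and such a fiber is finite. So $\bp$ has a limit there, and it extends holomorphically to a neighborhood of the closed disc. By the maximality of $\rho(\eta)$ we get (b). Part (a) follows from the uniqueness of analytic continuation. Part (d) is Cauchy's estimate, since the $j$-th derivative of $h\circ\bp$ is $(\partial^jh)\circ\bp$.

For (c), let $\mu(x)$ be the maximum of $\log|\phi_h(z)|$ over $h\in\mcH$ and $|z|=e^x$. By the maximum principle and Hadamard's three circles theorem, $\mu$ is nondecreasing and convex. If $(h,z)$ is extremal, then $z$ maximizes $|\phi_h|$ on its circle, so $\iota(h,z)=z\phi_h'(z)/\phi_h(z)$ is real. Moreover $\log|\phi_h(ze^x)|\leqslant\mu(\log|z|+x)$ for small real $x$, with equality at $x=0$. So $\iota(h,z)$ is a subgradient of $\mu$ at $\log\rho(\eta)$. Subgradients of $\mu$ are nonnegative and nondecreasing, which proves (c).

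It remains to pass to an arbitrary $\KK$. Consider the connected component containing $a$ of
\[
\{p\in Y\colon|y(p)-y(a)|<r,\ \ |h(p)-h(a)|<\eta|h(a)|\text{ for all }h\in\mcH\}.
\]
The radius $\rho(\eta)$ is the supremum of the $r$ for which $y-y(a)$ maps this component bijectively onto the open disc of radius $r$, and $\bp$ is the inverse map, extended by continuity. By Hardt's theorem these components form a semialgebraic family in $(a,\eta,r)$. Hence $\rho$ and $\bp$ are semialgebraic in all their arguments. For fixed $h$ and $m$, each assertion of the lemma is then a first-order statement with real parameters, and it holds over $\KK$ by transfer.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F.~Roy. Computing the first Betti number and describing the connected components of semi-algebraic sets. arXiv:math/0603248, 2006.
\bibitem{Billera} L.~J.~Billera. Homology of smooth splines: generic triangulations and a conjecture of Strang. \emph{Trans. Amer. Math. Soc.}, 310:325--340, 1988.
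\bibitem{BP} G.~Birkhoff and R.~S.~Pierce. Lattice-ordered rings. \emph{An. Acad. Brasil. Ci.}, 28:41--69, 1956.
\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{Delzell} C.~N.~Delzell. On the Pierce--Birkhoff conjecture over ordered fields. \emph{Rocky Mountain J. Math.}, 19:651--668, 1989.
\bibitem{DSS} M.~DiPasquale, F.~Sottile, and L.~Sun. Semialgebraic splines. \emph{Comput. Aided Geom. Design}, 55:29--47, 2017.
\bibitem{HRS} J.~Heintz, M.-F.~Roy, and P.~Solern\'o. Description of the connected components of a semialgebraic set in single exponential time. \emph{Discrete Comput. Geom.}, 11:121--140, 1994.
\bibitem{HI} M.~Henriksen and J.~R.~Isbell. Lattice-ordered rings and function rings. \emph{Pacific J. Math.}, 12:533--565, 1962.
\bibitem{Khovanskii} A.~G.~Khovanskii. Newton polyhedron, Hilbert polynomial, and sums of finite sets. \emph{Funct. Anal. Appl.}, 26:276--281, 1992.
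\bibitem{LL} Z.~Lai and L.-H.~Lim. Pierce--Birkhoff conjecture is true for splines. arXiv:2507.07976, 2025.
\bibitem{LLR} Z.~Lai, L.-H.~Lim, and J.~Ren. Pierce--Birkhoff conjecture is false. arXiv:2609.10420, 2026.
\bibitem{Lech} C.~Lech. Note on multiplicities of ideals. \emph{Ark. Mat.}, 4:63--86, 1960.
\bibitem{LMSS09} F.~Lucas, J.~J.~Madden, D.~Schaub, and M.~Spivakovsky. On connectedness of sets in the real spectra of polynomial rings. \emph{Manuscripta Math.}, 128:505--547, 2009.
\bibitem{LMSS12} F.~Lucas, J.~J.~Madden, D.~Schaub, and M.~Spivakovsky. Approximate roots of a valuation and the Pierce--Birkhoff conjecture. \emph{Ann. Fac. Sci. Toulouse Math.}, 21:259--342, 2012.
\bibitem{LSS} F.~Lucas, D.~Schaub, and M.~Spivakovsky. On the Pierce--Birkhoff conjecture. \emph{J. Algebra}, 435:124--158, 2015.
\bibitem{Madden} J.~J.~Madden. Pierce--Birkhoff rings. \emph{Arch. Math.}, 53:565--570, 1989.
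\bibitem{Mahe84} L.~Mah\'e. On the Pierce--Birkhoff conjecture. \emph{Rocky Mountain J. Math.}, 14:983--985, 1984.
\bibitem{Mahe07} L.~Mah\'e. On the Pierce--Birkhoff conjecture in three variables. \emph{J. Pure Appl. Algebra}, 211:459--470, 2007.
\bibitem{MMVY} A.~Mantzaflaris, B.~Mourrain, N.~Villamizar, and B.~Yuan. An algebraic framework for geometrically continuous splines. arXiv:2305.09096, 2023.
\bibitem{TaoVu} T.~Tao and V.~H.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem{Wagner} S.~Wagner. On the Pierce--Birkhoff conjecture for smooth affine surfaces over real closed fields. arXiv:0810.4800, 2008.
\end{thebibliography}
\end{document}
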